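\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A dimension-free central limit theorem\\ for the spectrum of convolution measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an isotropic convolution has the spectrum of a Gaussian measure, up to an error controlled by the Poincar\'e constants of its factors. Each reciprocal eigenvalue of its weighted Laplacian differs from the corresponding Ornstein--Uhlenbeck value by at most an absolute multiple of the largest of these constants. Along the central limit theorem, this gives convergence at the optimal rate $O(1/n)$, uniformly over the spectrum and in the dimension, with no smoothness or convexity assumption. For the first eigenvalue, this is the rate conjectured by Courtade after work of Johnson. For general covariance matrices the rate remains $O(1/n)$ in the absence of a resonance among the eigenvalues of the inverse covariance. At a resonance it is $O(n^{-1/2})$, which is also optimal.
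\end{abstract}

\section{Introduction}

Given a Borel probability measure $\mu$ on $\R^d$, write $\cA(\mu)$ for the class of $C^1$ functions $f$ such that $f$ and $|\nabla f|$ belong to $L^2(\mu)$. The Poincar\'e constant $C_P(\mu)$ is the least $C$ for which
\[
\Var_\mu(f)\le C\int|\nabla f|^2d\mu\qquad\text{for all }f\in\cA(\mu).
\]
It is the first member of a sequence. For $j\ge1$, put
\begin{equation}\label{minmax}
\lambda_j(\mu):=\inf_{E}\ \sup_{f\in E\setminus\{0\}}\frac{\int|\nabla f|^2d\mu}{\int f^2d\mu},
\qquad C_P^{(j)}(\mu):=\frac1{\lambda_j(\mu)},
\end{equation}
where $E$ runs over the $(j+1)$-dimensional subspaces of $\cA(\mu)$ that inject into $L^2(\mu)$. Then $C_P^{(1)}=C_P$. If the form $\int|\nabla f|^2d\mu$ is closable, as it is when $\mu$ has a continuous density, it defines a self-adjoint operator $L_\mu\ge0$, and $-L_\mu$ generates the Langevin dynamics of $\mu$. The numbers $0=\lambda_0\le\lambda_1\le\cdots$ then list the eigenvalues of $L_\mu$ below its essential spectrum; if there are finitely many, the remaining terms equal the bottom of the essential spectrum. For the standard Gaussian measure $\gamma$, the list consists of the integers $k\ge0$, each repeated $\binom{d+k-1}{k}$ times.

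Let $\nu_n$ be the law of $n^{-1/2}(X_1+\dots+X_n)$, where the $X_i$ are i.i.d., centered and isotropic. Borovkov and Utev \cite{BU} showed that $C_P$ is subadditive under convolution, and that the Gaussian is its only minimizer among centered laws on $\R$ of unit variance. Johnson \cite{J04} proved that $C_P(\nu_n)\to1$ in dimension one when $\nu_1$ has finite Poincar\'e constant and Fisher information. Courtade \cite{C}, whose paper is our starting point, proved that $C_P(\nu_n)$ is monotone and that $C_P(\nu_n)-1=O(1/\log n)$ in every dimension, assuming only $C_P(\nu_1)<\infty$. He observed that Johnson's argument also gives a logarithmic rate, and conjectured that the correct rate is $O(1/n)$. Under the same hypothesis, the rate $O(1/n)$ is known for the squared Wasserstein distance \cite{CFP}, and for relative entropy and Fisher information when these are finite \cite{ABBN,JB,Ma}. Related questions for the log-Sobolev constant are raised in \cite{CW}.

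Less is known about the rest of the spectrum. Under convexity assumptions, one-sided comparisons for all eigenvalues were obtained by Milman \cite{Mi} from contracting transport maps, and by Klartag and Putterman \cite{KP} along the heat flow. Bonnefont and Joulin \cite{BJ} bounded $\lambda_{d+1}$ from below by intertwining. Johnson \cite{J20} linked Fisher information in the central limit theorem to the second nontrivial eigenvalue of a different operator, a conditional expectation. In semiclassical analysis, the Birkhoff normal form describes the spectrum near the bottom of a smooth potential well in fixed dimension \cite{Sj,CV}. With $1/n$ in the role of Planck's constant, that theory suggests the shape of our results. It does not apply here, since our measures may be singular and the dimension is unrestricted.

We prove two theorems. The first says that the entire sequence $(C_P^{(j)}(\nu_n))_{j\ge1}$ converges uniformly to its Gaussian counterpart, with an error of at most an absolute constant times $C_P(\nu_1)/n$. It holds equally for summands with different laws. The second treats general covariance matrices, where a resonance can slow the convergence to $n^{-1/2}$. The proofs transplant functions of the sum to a Gaussian space and compare Rayleigh quotients there, using a flow along which norms are almost log-convex.

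\section{Presentation of Results}

\subsection{The spectrum of an isotropic convolution}

Throughout, $K$ denotes an absolute constant, not always the same one.

\begin{theorem}\label{thm:iso}
Let $\mu_1,\dots,\mu_n$ be probability measures on $\R^d$ with $C_P(\mu_i)\le R$ for all $i$. If $\mu=\mu_1\star\dots\star\mu_n$ has identity covariance, then
\[
\sup_{j\ge1}\big|C_P^{(j)}(\mu)-C_P^{(j)}(\gamma)\big|\le KR .
\]
\end{theorem}

The individual factors need not be isotropic, and none of the measures needs a density.

\begin{example}\label{ex:clt}
For standardized i.i.d.\ sums we may take $R=C_P(\nu_1)/n$. Hence
\begin{equation}\label{clt}
\sup_{j\ge1}\big|C_P^{(j)}(\nu_n)-C_P^{(j)}(\gamma)\big|\le \frac{K\,C_P(\nu_1)}{n}.
\end{equation}
The case $j=1$ is the conjecture of \cite{C}. If $\nu_1$ is log-concave, then $C_P(\nu_1)\le K$ by the recent solution of the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL,SZ}, and the right side becomes $K/n$.
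\end{example}

There is no relation between $n$ and $d$ in \eqref{clt}. In particular, it applies when $d$ is so large that $\nu_n$ and $\gamma$ are almost mutually singular. The next example shows that the rate is sharp for every $j$.

\begin{example}
Let $d=1$, let $\nu_1$ be the centered exponential law, so that $C_P(\nu_1)=4$, and let $n\ge2$. The operator of the Gamma law with density proportional to $x^{n-1}e^{-x}$ is $-f''-(\frac{n-1}{x}-1)f'$. Put $\theta=j/(2j+n-1)$. The Laguerre function $e^{\theta x}L_j^{(n-2)}((1-2\theta)x)$ is an eigenfunction with eigenvalue $\theta(1-\theta)$. It has $j$ positive zeros, so it is the $j$th eigenfunction by Sturm oscillation. After rescaling,
\[
C_P^{(j)}(\nu_n)-C_P^{(j)}(\gamma)=\frac1n\Big(4-\frac1j-\frac{n-1}{j+n-1}\Big)\in\Big[\frac2n,\frac4n\Big]\qquad\text{for all }j\ge1 .
\]
\end{example}

Combined with Courtade's Shearer-type inequality, Theorem \ref{thm:iso} also applies to discrete summands after a small amount of smoothing. Write $\gamma_t$ for the law $N(0,tI)$.

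\begin{example}
Suppose only that $B:=C_P(\nu_1\star\gamma_s)<\infty$ for some $s>0$. Then
\[
\sup_{j\ge1}\big|C_P^{(j)}(\nu_n\star\gamma_t)-C_P^{(j)}(\gamma_{1+t})\big|\le \frac{KsB}{nt}\qquad\text{for }\frac sn\le t\le s .
\]
To see this, split $X_1,\dots,X_n$ into $\lfloor nt/s\rfloor$ nonempty blocks of size at most $4s/t$, and add an independent $N(0,sI)$ vector to the sum of each block. By \cite[Example 2]{C}, $C_P(\nu_1^{\star r}\star\gamma_s)\le rB$ for all $r\ge1$. The Gaussian factor that is left over has variance at most $s\le B$. Now rescale and apply Theorem \ref{thm:iso}.
\end{example}

\subsubsection{Application to the Langevin operator}

The operator $L_\mu$ inherits the gaps and multiplicities of the Ornstein--Uhlenbeck operator, together with an approximate Wiener chaos decomposition.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm:iso}, suppose that the form is closable. Let $k\ge1$ be an integer with $Rk^2\le1/K$.
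\begin{enumerate}
\item[(i)] The spectrum of $L_\mu$ in $[k-\frac12,k+\frac12]$ consists of exactly $\binom{d+k-1}{k}$ eigenvalues, counted with multiplicity. They all lie within $KRk^2$ of $k$.
\item[(ii)] Every unit vector in the corresponding spectral subspace lies within $K\sqrt{Rk^3}$, in $L^2(\mu)$, of a polynomial of degree at most $k$.
\end{enumerate}
Moreover, for any value of $R$, there is a unitary map $\Phi$ from the mean-zero functions in $L^2(\gamma)$ onto those in $L^2(\mu)$ such that
\[
\|\Phi^{*}L_\mu^{-1}\Phi-L_\gamma^{-1}\|\le KR .
\]
\end{corollary}

\subsection{General covariance and resonance}

Now let $\mu$ have an invertible covariance matrix $\Sigma$, scaled so that $\|\Sigma\|=1$, and let $\gamma_\Sigma$ be the law $N(0,\Sigma)$. Denote the eigenvalues of $\Omega:=\Sigma^{-1}$ by $1=\omega_1\le\dots\le\omega_d$. The spectrum of $\gamma_\Sigma$ consists of the numbers $\sum_pk_p\omega_p$ with integers $k_p\ge0$. We measure the distance from resonance by
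\[
\eta:=\min_{1\le p,q,r\le d}|\omega_q+\omega_r-\omega_p|\in[0,1].
\]

\begin{theorem}\label{thm:gen}
For each $\chi\ge1$ there is a constant $K_\chi$ with the following property. If $\mu=\mu_1\star\dots\star\mu_n$ has covariance $\Sigma$ as above, with $\omega_d\le\chi$ and $C_P(\mu_i)\le R$ for all $i$, then
\[
\sup_{j\ge1}\big|C_P^{(j)}(\mu)-C_P^{(j)}(\gamma_\Sigma)\big|\le K_\chi\min\Big\{\frac R\eta,\ \sqrt R+R\Big\}.
\]
If all third central moments of $\mu$ vanish, the right side may be replaced by $K_\chi R$.
\end{theorem}

Theorem \ref{thm:iso} is the case $\chi=\eta=1$. Since $\eta\ge2-\omega_d$, i.i.d.\ sums converge at rate $1/n$ whenever the condition number of $\Sigma$ is less than $2$. This threshold cannot be raised, and the term $\sqrt R$ cannot be improved.

\begin{example}\label{ex:res}
Let $X_1=\big((\xi-\xi')/\sqrt2,\ (\xi+\xi')/2\big)$, where $\xi,\xi'$ are independent centered standard exponentials, and let $\nu_n$ be the law of $n^{-1/2}$ times a sum of $n$ independent copies of $X_1$. Here $\Omega=\operatorname{diag}(1,2)$ and $\lambda_2(\gamma_\Sigma)=\lambda_3(\gamma_\Sigma)=2$. We show at the end of Section \ref{sec:proofs} that
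\[
\lambda_2(\nu_n)=2-\frac2{\sqrt n}+O\Big(\frac1n\Big),\qquad \lambda_3(\nu_n)=2+\frac2{\sqrt n}+O\Big(\frac1n\Big).
\]
This is a probabilistic counterpart of the $1:2$ Fermi resonance.
\end{example}

\section{Proofs of main results}\label{sec:proofs}

We work in the setting of Theorem \ref{thm:gen}, in coordinates where $\Omega$ is diagonal. Constants $C,c>0$, and those implicit in $O(\cdot)$, depend only on $\chi$. Take independent $X_i\sim\mu_i$ and put
\[
Y_i:=\Omega^{1/2}(X_i-\EE X_i),\qquad S:=\sum_iY_i,\qquad \eps^2:=\chi R .
\]
Then $S$ is isotropic, and each $Y_i$ has Poincar\'e constant at most $\eps^2$. In particular $Y_i$ has moments of all orders \cite[Section 4.4]{BGL}, and its covariance $\Sigma_i$ is at most $\eps^2I$. The numbers $\lambda_j(\mu)$ are the min--max values \eqref{minmax} of $\cE(f)/\EE f(S)^2$, where
\[
\cE(f):=\EE\ip{\Omega\nabla f(S)}{\nabla f(S)} .
\]
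A \emph{test function} is a member of the class $\cA$ for the law of $S$.

The plan is as follows. We replace $f(S)$ by a Gaussian functional $F$ of the same norm, and $S$ by a standard Gaussian vector $Z$. At energies of order $m$, the form $\cE$ becomes an explicit perturbation of the Ornstein--Uhlenbeck form, up to an error $O(\eps^2m^2)$. To count eigenvalues we must then pass from $F$ to $\EE[F|Z]$. We show that this loses at most a factor $\exp(C\eps^2m^2)$ in norm. That factor can be very large, but a log-convexity argument converts it into an additive error $O(\eps^2m^2)$ in the Rayleigh quotient.

\subsection{Transfer to Gaussian space}

Let $\hh_i$ be the space of centered square-integrable functions of $Y_i$, and let $\hh:=\bigoplus_i\hh_i$. Let $(\xi(h))_{h\in\hh}$ be an isonormal Gaussian process, with $L^2$ space $\cF$ and Malliavin derivative $D$ (see \cite[Chapter 1]{Nu}). Write $F_l$ for the component of $F$ in the $l$th Wiener chaos, and $\cF_m$ for the sum of the chaoses of order at most $m$. We use $F_{\le l}$, $F_{\ge l}$, and so on for the corresponding sums of components. Thus $\|DF_l\|^2=l\|F_l\|^2$. Operators on $\cF$ act on Hilbert-space-valued variables by tensoring with the identity, which preserves their norms. All tensor products carry the Hilbert norm.

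Let $D_i$ be the $\hh_i$-component of $D$, and put $N_i:=D_i^*D_i$, so that $\sum_iN_i=D^*D$. By the Hoeffding decomposition, the rule
\[
J\prod_{i\in A}h_i(Y_i):=\prod_{i\in A}\xi(h_i),\qquad A\subset\{1,\dots,n\},\quad h_i\in\hh_i,
\]
defines an isometry of $L^2(Y_1,\dots,Y_n)$ into $\cF_n$. This is the substitution used in the invariance principle of \cite{MOO}. We call elements of its range \emph{multilinear}. If $\EE_i$ denotes integration in $Y_i$, then $N_iJ=J(1-\EE_i)$. For multilinear $U$ we have
\begin{equation}\label{multi}
\|N_iU\|=\|D_iU\|,\qquad D_iD_iU=0 .
\end{equation}

Define $\iota_i:\R^d\to\hh_i$ by $\iota_iv:=\ip v{Y_i}$. Then $\iota_i^*\iota_i=\Sigma_i$, so $\|\iota_i\|\le\eps$ and $\iota:=\sum_i\iota_i$ is an isometry of $\R^d$ into $\hh$. Hence $Z:=JS$ is a standard Gaussian vector. Split the derivative orthogonally as
\[
D=\iota a+b,\qquad a:=\iota^*D,\qquad b:=(1-\iota\iota^*)D .
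\]
Here $a=(a_1,\dots,a_d)$ is the gradient in $Z$, and $b$ is the gradient in the Gaussian variables independent of $Z$. We have $[a_p,a_q^*]=\delta_{pq}$, and $a,a^*$ commute with $b,b^*$. The operator $N_b:=b^*b$ has spectrum in $\{0,1,2,\dots\}$, and its kernel consists of the functions of $Z$. We write $\cG_m:=\cF_m\cap\ker N_b$ for the polynomials in $Z$ of degree at most $m$.

\begin{lemma}\label{lem:identity}
There is an operator $\cK:\hh\otimes\R^d\to\hh$ with $\|\cK\|\le\eps$ such that, for every test function $f$, the variables $F:=Jf(S)$ and $U:=J\nabla f(S)$ satisfy
\begin{equation}\label{identity}
DF=\iota U+\cR U,\qquad\text{where}\quad \cR U:=\cK DU-\sum_i\iota_iN_iU .
\end{equation}
Moreover, for every $m\ge0$,
\begin{equation}\label{tail}
\|F_{>m}\|\le\big((m+1)^{-1/2}+2\eps\big)\|U_{\ge m}\| .
\end{equation}
\end{lemma}

\begin{proof}
For $h$ in the class $\cA$ of $Y_i$ with $\EE h(Y_i)=0$ and $\EE\nabla h(Y_i)=0$, set $\cK_i(\nabla h):=h$. By the Poincar\'e inequality, $\cK_i$ is well defined and has norm at most $\eps$. Extend it to $\hh_i\otimes\R^d$ by continuity and by zero on the orthogonal complement, and put $\cK:=\bigoplus_i\cK_i$. Freezing all variables except $Y_i$ gives
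\[
(1-\EE_i)f(S)=\ip{\EE_i\nabla f(S)}{Y_i}+\cK_i(1-\EE_i)\nabla f(S).
\]
Applying $J$ in the frozen variables turns this into $D_iF=\iota_i(1-N_i)U+\cK_iD_iU$. Summing over $i$ gives \eqref{identity}.

The $\hh_i$ are orthogonal, so \eqref{multi} gives $\|\sum_i\iota_iN_iV\|\le\eps\|DV\|$ for multilinear $V$. The component of \eqref{identity} in chaos $l-1$ therefore yields
\[
\sqrt l\,\|F_l\|\le\|U_{l-1}\|+\eps\sqrt l\,\big(\|U_{l-1}\|+\|U_l\|\big).
\]
Divide by $\sqrt l$ and take the $\ell^2$ norm over $l>m$ to obtain \eqref{tail}.
\end{proof}

From now on, $m\ge16$ is an integer, and we assume and set
\begin{equation}\label{standing}
\eps\sqrt m\le c,\qquad\qquad \delta:=\eps^2m^2 .
\end{equation}
The constant $c$ is taken small enough for the finitely many steps below that require it. The constants $C$ do not grow as $c$ decreases.

Call $(F,U,\zeta)$ an \emph{admissible triple} if $F\in\cF_m$, $U\in\R^d\otimes\cF_{m-1}$ is multilinear, $\zeta\in\hh\otimes\cF_{m-1}$, and $DF=\iota U+\rho$ with $\rho:=\cR U+\zeta$. For such a triple,
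\begin{equation}\label{split}
U=aF-\iota^*\rho,\qquad bF=(1-\iota\iota^*)\rho,\qquad \|\cR U\|\le2\eps\sqrt m\,\|U\| .
\end{equation}
If $f$ is a polynomial of degree at most $m$, then $(F,U,0)$ is admissible. For an arbitrary test function, projecting \eqref{identity} onto $\cF_{m-1}$ shows that
\begin{equation}\label{trunc}
(F_{\le m},\,U_{<m},\,\zeta)\ \text{ is admissible, where }\ \zeta:=\cK DU_m,\quad \|\zeta\|\le\eps\sqrt m\,\|U_m\| .
\end{equation}
This $\zeta$ lies in chaos $m-1$.

\subsection{A cubic perturbation of the Ornstein--Uhlenbeck operator}

By a \emph{tensor} we mean a linear map $\alpha:\R^d\otimes\R^d\to\R^d$ whose entries satisfy $\alpha_{pqr}=\alpha_{prq}$, where $p$ is the output index. We write $\|\alpha\|$ for its operator norm. On $\cF_m$, define
\[
M:=a^*\Omega a+N_b,\qquad W_\alpha:=a^*\alpha\,a^2=\sum_{p,q,r}\alpha_{pqr}a_p^*a_qa_r,\qquad H_\alpha:=M-W_\alpha-W_\alpha^*,
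\]
where $W_\alpha^*$ is the adjoint within $\cF_m$. These operators commute with $N_b$, so they preserve $\cG_m$. The operator $M$ preserves each chaos and is at least $l$ on the $l$th one. The operator $W_\alpha$ lowers the order by one, and
\begin{equation}\label{Wbasic}
\|W_\alpha\|\le\|\alpha\|m^{3/2},\qquad [W_\alpha,M]=W_{\cD\alpha},\quad\text{where }(\cD\alpha)_{pqr}:=(\omega_q+\omega_r-\omega_p)\alpha_{pqr}.
\end{equation}

The relevant tensor comes from the third moments,
\[
\kappa(A):=\EE\big[\ip{AS}SS\big]=\sum_i\EE\big[\ip{AY_i}{Y_i}Y_i\big].
\]
For symmetric $A$, the map $y\mapsto Ay$ is the gradient of $\frac12\ip{Ay}y$. Therefore
\begin{equation}\label{kappa}
\iota^*\cK(\iota\otimes I)A=\tfrac12\kappa(A),\qquad\text{and so}\qquad\|\kappa\|\le2\eps .
\end{equation}
Put $\alpha_0:=\frac12\Omega\kappa$.

\begin{lemma}\label{lem:energy}
If $(F,U,\zeta)$ is admissible, $\|F\|\le1$ and $\|\zeta\|\le\eps m$, then $\|\rho\|\le6\eps m$ and
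\[
\big|\ip U{\Omega U}-\ip F{H_{\alpha_0}F}\big|\le C\big(\delta+\sqrt m\,\|\zeta\|\big).
\]
\end{lemma}

\begin{proof}
By \eqref{split}, $\|\rho\|\le2\eps\sqrt m(\sqrt m+\|\rho\|)+\eps m$, which gives the first claim. Differentiating $U=aF-\iota^*\rho$, we get
\[
DU=(\iota\otimes I)a^2F+baF-D\iota^*\rho .
\]
Since $\|baF\|=\|abF\|$ and $\|bF\|\le\|\rho\|$, each of the last two terms has norm at most $\sqrt m\|\rho\|$. Also $\iota^*\cR U=\iota^*\cK DU-\sum_i\Sigma_iN_iU$, and $0\le\sum_i\Sigma_i\otimes N_i\le\eps^2m$ on $\R^d\otimes\cF_m$. As $\|U\|\le C\sqrt m$, it follows from \eqref{kappa} that
\[
\big\|\iota^*\rho-\tfrac12\kappa\,a^2F\big\|\le C\eps^2m^{3/2}+\|\zeta\| .
\]
Consequently
\begin{align*}
\ip U{\Omega U}&=\ip{aF}{\Omega aF}-2\ip{aF}{\Omega\iota^*\rho}+O(\delta)\\
&=\ip F{a^*\Omega aF}-2\ip F{W_{\alpha_0}F}+O\big(\delta+\sqrt m\|\zeta\|\big).
\end{align*}
Finally, $\ip F{N_bF}=\|bF\|^2=O(\delta)$.
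\end{proof}

A product of two operators $W_\alpha$ has size $m^3$, but their commutators have size $m^2$. This cancellation is what makes our bounds uniform in $j$.

\begin{lemma}\label{lem:comm}
For tensors $\alpha,\beta$ and a unit vector $F\in\cF_m$,
\begin{align*}
\ip F{[W_\alpha,W_\alpha^*]F}&\le5\|\alpha\|^2m^2,\\
\big|\ip F{[W_\beta,W_\alpha+W_\alpha^*]F}\big|&\le C\|\alpha\|\|\beta\|\big(m^2+m^3\|F_m\|^2\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $W_\alpha^\dagger:=(a^2)^*\alpha^*a$ be the untruncated adjoint. Moving every $a_p^*$ to the left by means of $[a_p,a_q^*]=\delta_{pq}$ gives
\begin{align*}
[W_\beta,W_\alpha]&=2a^*\big(\beta(I\otimes\alpha)-\alpha(I\otimes\beta)\big)a^3,\\
[W_\beta,W_\alpha^\dagger]&=(a^2)^*\big(4(\beta\otimes I)(I\otimes\alpha^*)-\alpha^*\beta\big)a^2+2a^*\beta\alpha^*a .
\end{align*}
On $\cF_m$ we have $\|a^k\|^2\le m(m-1)\cdots(m-k+1)$. So these operators have norms at most $4\|\alpha\|\|\beta\|m^2$ and $5\|\alpha\|\|\beta\|m^2$, respectively. Since $W_\alpha^*F=W_\alpha^\dagger(F-F_m)$,
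\[
\ip F{[W_\beta,W_\alpha^*]F}=\ip F{[W_\beta,W_\alpha^\dagger]F}-\ip{W_\beta^\dagger F_m}{W_\alpha^\dagger F_m}.
\]
The last inner product is nonnegative if $\alpha=\beta$. In general its absolute value is at most $\|\alpha\|\|\beta\|(m+1)^3\|F_m\|^2$.
\end{proof}

Let $\ell_0(\alpha)\le\ell_1(\alpha)\le\cdots$ be the eigenvalues of $H_\alpha$ on the finite-dimensional space $\cG_m$. We only use indices $j$ with $\lambda_j(\gamma_\Sigma)\le m/16$. For these, $\ell_j(0)=\lambda_j(\gamma_\Sigma)$, because the Hermite polynomials with eigenvalue at most $m$ belong to $\cG_m$. Weyl's inequality then gives
\begin{equation}\label{weyl}
|\ell_j(\alpha)-\lambda_j(\gamma_\Sigma)|\le2\|\alpha\|m^{3/2}.
\end{equation}
The next lemma is a dimension-free version of the first step of the Birkhoff normal form.

\begin{lemma}\label{lem:normal}
Suppose that $\lambda_j(\gamma_\Sigma)\le m/16$, and that $\|\alpha\|$ and $\|\alpha+\cD\beta\|$ are at most $\tau$, where $\tau\sqrt m\le1/32$. Then
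\[
|\ell_j(\alpha+\cD\beta)-\ell_j(\alpha)|\le C\tau\|\beta\|m^2 .
\]
\end{lemma}

\begin{proof}
For $s\in[0,1]$, let $\sigma:=\alpha+s\cD\beta$ and $\ell(s):=\ell_j(\sigma)$. By \eqref{weyl}, $\ell(s)\le m/8$. The function $\ell$ is continuous and piecewise analytic. At all but finitely many $s$, we have $\ell'(s)=-2\ip G{W_{\cD\beta}G}$ for a unit eigenvector $G\in\cG_m$ of $H_\sigma$ with eigenvalue $\ell(s)$. Since $\ip G{[W_\beta,H_\sigma]G}=0$, \eqref{Wbasic} gives
\[
\ip G{W_{\cD\beta}G}=\ip G{[W_\beta,W_\sigma+W_\sigma^*]G}.
\]
For $m/2\le l\le m$, project the equation $(M-\ell(s))G=(W_\sigma+W_\sigma^*)G$ onto the chaoses of order at least $l$. This yields $\frac{3m}8\|G_{\ge l}\|\le\frac m{16}\|G_{\ge l-1}\|$, and hence $\|G_m\|\le2^{-m/2}$. Lemma \ref{lem:comm} now gives $|\ell'(s)|\le C\tau\|\beta\|m^2$.
\end{proof}

\subsection{An almost log-convex flow}

For $|t|\le1$, put
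\[
\alpha_t:=e^{t\cD}\alpha_0=e^{-t\Omega}\alpha_0(e^{t\Omega}\otimes e^{t\Omega}),\qquad\text{so that}\quad\|\alpha_t\|\le C\eps .
\]
Define invertible operators $T_t$ on $\cF_m$ by
\[
\dot T_t=B_tT_t,\qquad T_0=I,\qquad B_t:=M-2W_{\alpha_t}.
\]
They and their inverses commute with $N_b$ and preserve $\cF_l$ for each $l\le m$. The following computation is in the spirit of the logarithmic convexity method of Agmon and Nirenberg \cite{AN}. The time dependence of $\alpha_t$ is chosen to cancel the terms of first order in $\eps$.

\begin{lemma}\label{lem:convex}
For nonzero $F\in\cF_m$, the function $\phi_F(t):=\log\|T_tF\|$ satisfies
\[
\phi_F'(t)=\frac{\ip{T_tF}{H_{\alpha_t}T_tF}}{\|T_tF\|^2},\qquad\phi_F''(t)\ge-C\delta .
\]
\end{lemma}

\begin{proof}
Write $W=W_{\alpha_t}$, $H=H_{\alpha_t}$ and $v=T_tF/\|T_tF\|$. Then $B_t=H+Q$ with $Q:=W^*-W$ antisymmetric, which gives the first formula. Differentiating again,
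\[
\phi_F''=2\big(\|Hv\|^2-\ip v{Hv}^2\big)+\ip v{(\dot H+[H,Q])v}.
\]
The first term is nonnegative. By \eqref{Wbasic}, $[M,Q]=W_{\cD\alpha_t}+W_{\cD\alpha_t}^*=-\dot H$. Hence $\dot H+[H,Q]=-2[W,W^*]$, and Lemma \ref{lem:comm} applies.
\end{proof}

\begin{lemma}\label{lem:conj}
For $|t|\le1$, $F\in\cF_m$ and $V\in\R^d\otimes\cF_{m-1}$,
\begin{equation}\label{conj}
\|T_taF\|\le C\sqrt m\,\|T_tF\|,\qquad\|T_ta^*V\|\le C\sqrt m\,\|T_tV\| .
\end{equation}
Moreover $T_tb=e^{-t}bT_t$ on $\cF_m$, and $T_tb^*=e^tb^*T_t$ on $\hh\otimes\cF_{m-1}$. Finally, if $\zeta$ lies in chaos $m-1$, then $\|T_{-1}\zeta\|\le e^{-m/2}\|\zeta\|$.
\end{lemma}

\begin{proof}
Put $T_{t,s}:=T_tT_s^{-1}$, so that $\partial_sT_{t,s}=-T_{t,s}B_s$. Let $\hat a(s):=T_{t,s}\,a\,T_{t,s}^{-1}$ on $\cF_m$, and let $\check a(s):=T_{t,s}\,a^*\,T_{t,s}^{-1}$ on $\R^d\otimes\cF_{m-1}$. The commutation relations give
\[
[a_p,B_s]=\omega_pa_p-2\sum_{q,r}(\alpha_s)_{pqr}a_qa_r,\qquad
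[a_q^*,B_s]=-\omega_qa_q^*+4\sum_{p,r}(\alpha_s)_{pqr}a_p^*a_r .
\]
Conjugating by $T_{t,s}$, we obtain $\partial_s\hat a=\Omega\hat a-2\alpha_s\hat a^2$ and $\partial_s\check a=-\check a\Omega+4\check a\alpha_s\hat a$. Therefore
\[
\|\partial_s\hat a\|\le(\chi+C\eps\|\hat a\|)\|\hat a\|,\qquad\|\partial_s\check a\|\le(\chi+C\eps\|\hat a\|)\|\check a\| .
\]
Both $\|\hat a\|$ and $\|\check a\|$ are at most $\sqrt m$ at $s=t$. As long as $C\eps\|\hat a\|\le1$, Gr\"onwall's lemma bounds them by $e^{\chi+1}\sqrt m$. By \eqref{standing} and continuity, this bound persists up to $s=0$, proving \eqref{conj}.

The identities for $b$ and $b^*$ follow from $[b,B_s]=b$ and $[b^*,B_s]=-b^*$.

For the last claim, put $\Psi(s):=T_{-1,s}\,e^{(1+s)M}$ for $-1\le s\le0$. Then $\Psi(-1)=I$, and by \eqref{Wbasic},
\[
\Psi'(s)=2\Psi(s)e^{-(1+s)M}W_{\alpha_s}e^{(1+s)M}=2\Psi(s)W_{\alpha_{2s+1}} .
\]
Thus $\|T_{-1}e^M\|\le\exp(C\eps m^{3/2})\le e^{m/4}$. Since $\|e^{-M}\zeta\|\le e^{1-m}\|\zeta\|$, the claim follows.
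\end{proof}

The next estimate is the heart of the proof. It shows that a transplanted function of $S$ is controlled by its conditional expectation given $Z$, all along the flow.

\begin{lemma}\label{lem:key}
Let $(F,U,\zeta)$ be admissible, and put $G:=\EE[F|Z]$. For $|t|\le1$,
\[
\|T_tF\|^2\le e^{C\delta}\big(\|T_tG\|^2+C\|T_t\zeta\|^2\big).
\]
\end{lemma}

\begin{proof}
Fix $\Delta\in[1,m]$, to be chosen later; the constants below do not depend on it. Define nonincreasing positive weights by $w(0)=1$ and $w(l)^2=w(l-1)^2\min\{1,l/\Delta\}$. For Hilbert-space-valued $V$ of order at most $m$, put
\[
\|V\|_w:=\|w(N_b)T_tV\| .
\]
Write $V^{(l)}$ for the component of $V$ on which $N_b=l$. Since $a$, $a^*$ and $T_t$ commute with $N_b$, \eqref{conj} shows that $a$ and $a^*$ have norm at most $C\sqrt m$ for $\|\cdot\|_w$. Since $b$ lowers $N_b$ by one and $l\,w(l-1)^2=\max\{l,\Delta\}w(l)^2$, we have
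\begin{equation}\label{bnorm}
\|bV\|_w^2=e^{-2t}\sum_{l\ge1}\max\{l,\Delta\}\,\|V^{(l)}\|_w^2 .
\end{equation}
In particular, $\|DV\|_w\le C\sqrt m\|V\|_w$.

We claim that the first identity in \eqref{multi} survives in the form
\begin{equation}\label{hardcore}
\|N_iU\|_w\le C\|D_iU\|_w .
\end{equation}
Let $V:=D_iU$, and let $b_i:=D_i-\iota_ia$ be the $\hh_i$-component of $b$. Then
\[
N_iU=a^*\iota_i^*V+b_i^*V ,
\]
and the first term has $\|\cdot\|_w$-norm at most $C\eps\sqrt m\|V\|_w$. For the second, we use the divergence bound $\|b_i^*V'\|^2\le\|V'\|^2+\|b_iV'\|^2$, valid for all $\hh_i$-valued $V'$ of finite order. Indeed, in an orthonormal basis $(h_p)$ of $\hh_i$, the components of $b_i$ satisfy $[b_{i,p},b_{i,q}^*]=\ip{(1-\iota\iota^*)h_p}{h_q}$, so that
\[
\|b_i^*V'\|^2=\|(1-\iota\iota^*)V'\|^2+\sum_{p,q}\ip{b_{i,q}V'_p}{b_{i,p}V'_q}.
\]
Apply this bound to each $(T_tV)^{(l)}$. The operator $b_i^*$ raises $N_b$ by one, $b_i$ lowers it by one, and $w$ is nonincreasing. With Lemma \ref{lem:conj}, this gives
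\[
\|b_i^*V\|_w\le C\big(\|V\|_w+\|b_iV\|_w\big).
\]
By \eqref{multi}, $D_iV=0$. Hence $b_iV=-\iota_iaV$, and $\|b_iV\|_w\le C\eps\sqrt m\|V\|_w$. This proves \eqref{hardcore}.

It follows that
\[
\|\cR U\|_w\le\eps\|DU\|_w+\eps\Big(\sum_i\|N_iU\|_w^2\Big)^{1/2}\le C\eps\|DU\|_w\le C\eps\sqrt m\,\|U\|_w .
\]
By \eqref{standing}, the first identity in \eqref{split} now gives $\|U\|_w\le C\sqrt m\|F\|_w+2\|\zeta\|_w$. The second then gives $\|bF\|_w\le C\eps m\|F\|_w+C\|\zeta\|_w$. Compare this with \eqref{bnorm}, noting that $F^{(0)}=G$ and $w\le1$. We obtain
\[
\Delta\big(\|F\|_w^2-\|T_tG\|^2\big)\le C_0\big(\delta\|F\|_w^2+\|T_t\zeta\|^2\big),
\]
with $C_0$ independent of $\Delta$. Choose $\Delta:=1+2C_0\delta$, which is at most $m$ by \eqref{standing}. Rearranging,
\[
\|F\|_w^2\le(1+C_0\delta)\big(\|T_tG\|^2+C_0\|T_t\zeta\|^2\big).
\]

It remains to remove the weights. With $q:=\lfloor\Delta\rfloor$, we have $w(l)^{-2}\le\Delta^q/q!$ for all $l$. This bound equals $\Delta$ if $\Delta<2$, and is always at most $e^\Delta$. In either case it is at most $e^{2(\Delta-1)}=e^{4C_0\delta}$, so $\|T_tF\|^2\le e^{4C_0\delta}\|F\|_w^2$.
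\end{proof}

\subsection{Proof of Theorems \ref{thm:iso} and \ref{thm:gen}}

We first show that the spectrum of $\mu$ is determined, to the required accuracy, by its moments of order two and three.

\begin{proposition}\label{prop}
Let $j\ge1$, $\lambda:=\lambda_j(\gamma_\Sigma)$ and $m:=\lceil16\lambda\rceil$. If \eqref{standing} holds, then
\[
|\lambda_j(\mu)-\ell_j(\alpha_0)|\le C\eps^2\lambda^2 .
\]
\end{proposition}

\begin{proof}
Since $\alpha_{\pm1}-\alpha_0=\cD\int_0^{\pm1}\alpha_s\,ds$, Lemma \ref{lem:normal} gives $|\ell_j(\alpha_{\pm1})-\ell_j(\alpha_0)|\le C\delta$. It is therefore enough to prove that
\[
\ell_j(\alpha_{-1})-C\delta\le\lambda_j(\mu)\le\ell_j(\alpha_1)+C\delta .
\]

\emph{Upper bound.} Let $f$ be a polynomial of degree at most $m$, with admissible triple $(F,U,0)$, and put $G:=\EE[F|Z]\in\cG_m$. If $G=0$, then $F=0$ by Lemma \ref{lem:key}. If $F=0$, then $U=0$ by \eqref{split}; that is, $f(S)=0$ a.s.\ implies $\nabla f(S)=0$ a.s. Iterating, all derivatives of $f$ then vanish at some point, so $f=0$. Thus $f\mapsto G$ is injective. By equality of dimensions, it is a bijection onto $\cG_m$.

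Let $E$ be the space of those $f$ for which $T_1G$ lies in the span of the first $j+1$ eigenvectors of $H_{\alpha_1}$ on $\cG_m$. It has dimension $j+1$ and injects into $L^2$. For $f\in E$ with $\|F\|=1$, Lemmas \ref{lem:convex} and \ref{lem:key} and the inequality $\|G\|\le\|F\|$ give
\begin{align*}
\ip F{H_{\alpha_0}F}=\phi_F'(0)&\le\phi_F(1)-\phi_F(0)+C\delta\\
&\le\phi_G(1)-\phi_G(0)+C\delta\ \le\ \phi_G'(1)+C\delta\ \le\ \ell_j(\alpha_1)+C\delta .
\end{align*}
By Lemma \ref{lem:energy}, $\cE(f)\le\ell_j(\alpha_1)+C\delta$.

\emph{Lower bound.} Put $\ell:=\ell_j(\alpha_{-1})$. By \eqref{weyl} and \eqref{standing}, $\ell\le m/8$. Let $E$ be any space allowed in \eqref{minmax}. For $f\in E$, let $F,U$ be as in Lemma \ref{lem:identity}, let $(F',U',\zeta)$ be the triple \eqref{trunc}, and put $G:=\EE[F'|Z]$. As $\dim E=j+1$, we can choose $f\in E$ with $\|F\|=1$ such that $T_{-1}G$ is orthogonal to the first $j$ eigenvectors of $H_{\alpha_{-1}}$ on $\cG_m$.

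We must show that $\cE(f)\ge\ell-C\delta$, so we may assume that $\cE(f)\le\ell$. Then $\|U\|^2\le m/8$, and \eqref{trunc} and \eqref{tail} give
\begin{equation}\label{small}
\|\zeta\|\le\eps m,\qquad\|F_{>m}\|^2\le\frac2m\|U_{\ge m}\|^2\le\frac14 .
\end{equation}
If $G\ne0$, then $\phi_G'(-1)\ge\ell$ by the choice of $f$. So Lemma \ref{lem:convex} gives $\|T_{-1}G\|\le e^{-\ell+C\delta}\|G\|$, and this also holds if $G=0$. By Lemma \ref{lem:conj}, $\|T_{-1}\zeta\|^2\le e^{-m}\delta\le e^{-2\ell}\delta$. Since $\|G\|\le\|F'\|$ and $\|F'\|^2\ge3/4$, Lemma \ref{lem:key} now yields
\[
\|T_{-1}F'\|\le e^{-\ell+C\delta}\|F'\| .
\]
Using Lemma \ref{lem:convex} once more,
\[
\frac{\ip{F'}{H_{\alpha_0}F'}}{\|F'\|^2}=\phi_{F'}'(0)\ge\phi_{F'}(0)-\phi_{F'}(-1)-C\delta\ge\ell-C\delta .
\]
Finally, apply Lemma \ref{lem:energy}, noting that $\sqrt m\|\zeta\|\le\sqrt\delta\,\|U_{\ge m}\|$:
\begin{align*}
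\cE(f)&\ge\ip{U'}{\Omega U'}+\|U_{\ge m}\|^2\\
&\ge\ell\|F'\|^2-C\delta-C\sqrt\delta\,\|U_{\ge m}\|+\|U_{\ge m}\|^2\\
&\ge\ell\|F'\|^2+\tfrac12\|U_{\ge m}\|^2-C\delta .
\end{align*}
By \eqref{small}, $\frac12\|U_{\ge m}\|^2\ge\frac m4\|F_{>m}\|^2\ge\ell\|F_{>m}\|^2$. Hence $\cE(f)\ge\ell-C\delta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:iso} and \ref{thm:gen}]
Put $\Lambda:=c'\eps^{-2}$, where $c'>0$ is small and depends only on $\chi$. Suppose first that $\lambda:=\lambda_j(\gamma_\Sigma)\le\Lambda$, so that Proposition \ref{prop} applies. By \eqref{weyl},
\[
|\ell_j(\alpha_0)-\lambda|\le C\eps\lambda^{3/2},
\]
and the left side vanishes if $\kappa=0$.

If $\eta>0$, we can also solve $\cD\beta=\alpha_0$ with $\|\beta\|\le C\eps/\eta$, by the argument of \cite{BDM}. A smooth function equal to $1/x$ for $|x|\ge1$ lies in $H^1(\R)$, so its Fourier transform is integrable. By scaling, there is $\psi$ with $\|\psi\|_{L^1}\le C/\eta$ and $\int\psi(t)e^{itx}dt=1/x$ for $|x|\ge\eta$. Take $\beta:=\int\psi(t)e^{it\cD}\alpha_0\,dt$. This is a real tensor, and it has the stated norm because $e^{it\cD}$ acts by multiplying on both sides by unitary matrices. Lemma \ref{lem:normal} with $\alpha=0$ gives
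\[
|\ell_j(\alpha_0)-\lambda|\le C\eps^2\lambda^2/\eta .
\]

Combining these bounds with Proposition \ref{prop},
\[
|\lambda_j(\mu)-\lambda|\le C\eps^2\lambda^2+C\min\{\eps\lambda^{3/2},\ \eps^2\lambda^2/\eta\},
\]
where the last term is absent if $\kappa=0$. For $c'$ small, the right side is at most $\lambda/2$. Therefore
\[
\big|C_P^{(j)}(\mu)-C_P^{(j)}(\gamma_\Sigma)\big|\le\frac{2|\lambda_j(\mu)-\lambda|}{\lambda^2}\le C\eps^2+C\min\{\eps,\ \eps^2/\eta\},
\]
again without the last term if $\kappa=0$. Since $\eta\le1$ and $\eps^2=\chi R$, this is the required bound.

Now suppose that $\lambda>\Lambda$. Then $C_P^{(j)}(\gamma_\Sigma)\le C\eps^2$, and it suffices to prove the same for $\mu$. If $\Lambda\ge1$, then since $\omega_1=1$ there is $1\le j'<j$ with $\lambda_{j'}(\gamma_\Sigma)=\lfloor\Lambda\rfloor$. The first case gives $\lambda_j(\mu)\ge\lambda_{j'}(\mu)\ge\lfloor\Lambda\rfloor/2\ge\Lambda/4$. If $\Lambda<1$, then $\eps^2>c'$, and \eqref{tail} with $m=0$ gives $C_P^{(j)}(\mu)\le C_P(\mu)\le(1+2\eps)^2\le C\eps^2$.
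\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $Rk^2$ is small enough, Theorem \ref{thm:iso} gives $|\lambda_j(\mu)-\lambda_j(\gamma)|\le CRk^2<1/2$ whenever $\lambda_j(\gamma)\le k+1$. Part (i) follows from the min--max principle and the monotonicity of $\lambda_j(\mu)$ in $j$.

For (ii), we may assume that $\mu$ is centered and that $\eps k^{3/2}$ is small. Take $m=16k$. The injective map $f\mapsto G$ from the proof of Proposition \ref{prop} sends the polynomials of degree at most $k$ onto $\cG_k$. Let $E$ be the preimage of the $k$th chaos of $Z$, so that $\dim E=\binom{d+k-1}k$. Take $g\in E$ of unit norm, and put $P:=Jg(S)$.

Let $f$ be a test function with $\|f\|^2+\cE(f)/m\le1$, and let $F'$ be its truncation as in \eqref{trunc}. By \eqref{split} and the bound on $\rho$ in Lemma \ref{lem:energy}, the bilinear form of $\cE$ satisfies
\[
\cE(f,g)-k\ip fg=\ip{F'}{(a^*a-k)P}+O(\eps m^{3/2}).
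\]
The operator $a^*a-k$ commutes with $N_b$ and annihilates $\EE[P|Z]$. So the inner product on the right has absolute value at most $m\|bF'\|\|bP\|=O(\eps^2m^3)$. By homogeneity and density,
\[
|\cE(f,g)-k\ip fg|\le C\eps k^{3/2}\big(\|f\|^2+\cE(f)/m\big)^{1/2}
\]
on the whole form domain. Let $\Pi$ be the spectral projection of $L_\mu$ on $[k-\frac12,k+\frac12]$, and take $f=\operatorname{sign}(L_\mu-k)(1-\Pi)g$. Since $1+x/m\le5|x-k|$ for $|x-k|\ge\frac12$, the spectral theorem gives $\|(1-\Pi)g\|\le C\eps k^{3/2}\le\frac12$. Thus $\Pi$ is injective on $E$. By (i), it maps $E$ onto the range of $\Pi$, and (ii) follows.

For the last assertion, let $K$ be the constant of Theorem \ref{thm:iso}. On mean-zero functions, the essential spectrum of $L_\mu^{-1}$ is bounded by $\lim_jC_P^{(j)}(\mu)\le KR$. So $C_P^{(j)}(\mu)$ is an eigenvalue for each of the finitely many $j$ with $C_P^{(j)}(\gamma)>2KR$. Let $\Phi$ match the corresponding orthonormal eigenvectors, and extend it by any unitary map between the orthogonal complements, which are separable and infinite-dimensional. On these complements both operators lie between $0$ and $3KR$. Hence $\|\Phi^*L_\mu^{-1}\Phi-L_\gamma^{-1}\|\le3KR$.
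\end{proof}

It remains to verify Example \ref{ex:res}. There $\eps^2=O(1/n)$ and $m=32$, and $\alpha_0$ is $n^{-1/2}$ times a fixed tensor, with $(\alpha_0)_{211}=\kappa_{211}=\sqrt{2/n}$. The eigenspace of $M$ on $\cG_m$ for the eigenvalue $2$ has the orthonormal basis $Z_2$, $(Z_1^2-1)/\sqrt2$. In this basis, the compression of $W_{\alpha_0}+W_{\alpha_0}^*$ has zero diagonal and off-diagonal entries $\sqrt2\,(\alpha_0)_{211}=2/\sqrt n$. First-order perturbation theory on the fixed space $\cG_m$ shows that $\ell_2(\alpha_0)$ and $\ell_3(\alpha_0)$ equal $2\mp2/\sqrt n+O(1/n)$. Proposition \ref{prop} transfers this to $\lambda_2(\nu_n)$ and $\lambda_3(\nu_n)$.

\end{document}
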